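# Generalized quadrangles with regular points: the finite case and the mixed quadrangle conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite thick generalized quadrangle in which all points are regular is $W(q)$ or $H(3,q^2)$. We also prove that a thick generalized quadrangle, finite or infinite, in which all points and all lines are regular is a Moufang quadrangle of mixed type. No automorphisms are assumed: the main step constructs special Moufang sets from regularity alone. As an application we classify the finite spaces satisfying Cuypers' axioms for geometries of hyperbolic lines.

## 1. Introduction

All generalized quadrangles are thick. We write $x\perp y$ if the points $x,y$ are equal or collinear; otherwise they are *opposite*. For opposite $x,y$, the set $\{x,y\}^{\perp\perp}$ is a *hyperbolic line*.

A point $x$ is *regular* if, for every $y$ opposite $x$, any point collinear with two points of $\{x,y\}^\perp$ is collinear with all of them. Regular lines are defined dually. A *symmetry about $p$* is an automorphism fixing $p^\perp$ pointwise. A regular point $p$ is a *centre of symmetry* if these symmetries are transitive on $H\setminus\{p\}$ for every hyperbolic line $H$ through $p$.

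Cuypers [C] gives axioms under which a partial linear space is the geometry of hyperbolic lines of a polar space. In rank at least 3, Tits' classification then identifies the space. In rank 2 his main theorem gives an unidentified generalized quadrangle. For finite spaces, identifying it comes down to the first of two long-standing problems.

**Problem 1.** Is every finite generalized quadrangle with all points regular isomorphic to $W(q)$ or $H(3,q^2)$?

**Problem 2** (the mixed quadrangle conjecture; see [SV]). Is every generalized quadrangle with all points and all lines regular a Moufang quadrangle of mixed type?

### Previous results

The best results known to me need additional hypotheses.

* Benson settled Problem 1 for quadrangles of order $(s,s)$ [PT, 5.2.1]. Schroth [Sch] proved an infinite analogue.
* Tallini, Mazzocca and J. A. Thas characterized $H(3,q^2)$ or its dual under further configurational or subquadrangle hypotheses [PT, §§5.3–5.4].
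* Thas and Van Maldeghem [TV] treated the finite case assuming Veblen's axiom in the associated dual nets.
* Struyve and Van Maldeghem [SV] settled Problem 2 assuming Veblen's axiom or a weak form of Desargues' axiom.
* Cuypers' finite classification [C, Theorem 1.3] assumes that all planes are dual affine planes or classical unitals, together with an intersection condition.

### New results

**Main Theorem.** *Let $Q$ be a generalized quadrangle in which every point is regular. Suppose that at least one of the following holds.*

* *(a) Some point lies on only finitely many lines.*
* *(b) Every line is regular.*
* *(c) For every point $p$, any two intersecting hyperbolic lines in $p^\perp$ generate a dual affine plane in the geometry of hyperbolic lines.*

*Then every point is a centre of symmetry, and $Q$ is Moufang.*

This solves both problems.

**Theorem A.** *A finite generalized quadrangle with all points regular is isomorphic to $W(q)$ or $H(3,q^2)$. Dually, one with all lines regular is isomorphic to $Q(4,q)$ or $Q(5,q)$.*

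**Theorem B.** *A generalized quadrangle with all points and all lines regular is a Moufang quadrangle of mixed (indifferent) type.*

**Corollary C.** *A finite partial linear space satisfying the hypotheses of [C, Theorem 1.1], including (e), is the geometry of hyperbolic lines of a nondegenerate symplectic or Hermitian polar space.*

Here condition (d) of that theorem is read as in [C, 3.1], so that $x^\perp$ may contain the whole plane.

I do not settle the case of arbitrary infinite quadrangles with regular points, although Sections 2 and 3 apply to them. The literature is cited from memory.

### Results used

A *Moufang set* is a set $B$, with $|B|\ge3$, together with groups $U_b\le \mathrm{Sym}(B)$ for $b\in B$. Each $U_b$ fixes $b$ and is regular on $B\setminus\{b\}$, and $\alpha^{-1}U_c\alpha=U_{c^\alpha}$ for all $\alpha\in U_b$ and $c\in B$. Permutations act on the right. The group $G=\langle U_b:b\in B\rangle$ is 2-transitive.

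The Moufang set is *special* if, for all distinct $c,d,e\in B$,
$$\alpha\in U_c,\quad \beta\in U_d,\quad e^\alpha=d,\quad e^\beta=c\quad\Longrightarrow\quad d^\alpha=c^\beta. \tag{Sp}$$
This is the usual condition $(-x)^\tau=-(x^\tau)$. Indeed, if $c=\infty$, $d=0$, the element $\tau\in G$ interchanges them, and $e=x^\tau$, then $d^\alpha=-(x^\tau)$ and $c^\beta=(-x)^\tau$.

Besides textbook group theory, the construction of the symmetries uses only the following two facts, both in case (a).

**(E1)** For a finite special Moufang set on $q+1$ points, $q$ is a prime power and $G=\mathrm{PSL}_2(q)$, with its natural action and root groups [DS, Se].

**(E2)** If $q$ is a power of the prime $r$, the $r'$-part of the Schur multiplier of $\mathrm{PSL}_2(q)$ has order $\gcd(2,q-1)$ (Schur).

The classification theorems used afterwards are stated in Section 7.

## 2. Moufang sets from regularity

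In Sections 2–6, every point of $Q$ is regular. We use the following standard consequences of the definitions.

* Three pairwise collinear points lie on a line.
* Two opposite points lie on a unique hyperbolic line, whose points are pairwise opposite.
* If $A$ is a hyperbolic line, then so is $A^\perp$. Moreover $A^{\perp\perp}=A$, and $A^\perp=\{a,a'\}^\perp$ for any distinct $a,a'\in A$.
* Every line through a point of $A$ meets $A^\perp$ exactly once.

Fix a hyperbolic line $A$ and put $B=A^\perp$. The lines $ab$, with $a\in A$ and $b\in B$, are called *rulings*. They are exactly the lines meeting $A\cup B$. Two rulings $ab$ and $a'b'$ are disjoint if $a\ne a'$ and $b\ne b'$. All other lines of $Q$ are called *cross lines*.

An *inner point* is a point outside $A\cup B$ that lies on a ruling. This ruling $ab$ is unique. We call $(a,b)$ the *type* of the inner point $x$, and write $x_A=a$, $x_B=b$. Write $x\sim y$ if $x,y$ are distinct inner points on a cross line. In that case $x_A\neq y_A$ and $x_B\ne y_B$.

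The quadrangle axiom gives two facts.

**(F1)** If $x$ is inner, $a\ne x_A$ and $b\ne x_B$, then exactly one inner point $y$ of type $(a,b)$ satisfies $y\sim x$.

**(F2)** A cross line $K$ has exactly one inner point with any given $A$-coordinate, and exactly one with any given $B$-coordinate. So the types of its inner points form the graph of a bijection $\pi_K:A\to B$.

**Lemma 2.1.** *Let $x,x',y,y'$ be inner points with $x_A=x'_A$ and $y_B=y'_B$. If $y\sim x$, $y\sim x'$ and $y'\sim x$, then $y'\sim x'$.*

*Proof.* Put $a=x_A$ and $b=y_B$. The point $y$ is opposite $a$, and $\{y,a\}^\perp$ contains $b,x,x'$. Since $y'$ is collinear with $b$ and $x$, regularity makes it collinear with $x'$. Also $y'_A\ne a$, so $y'\sim x'$. ∎

The next lemma is the key step.

**Lemma 2.2.** *In Lemma 2.1, put $K=yx$, $K'=yx'$, $M=y'x$ and $M'=y'x'$. Then*
$$\pi_K^{-1}\pi_{K'}=\pi_M^{-1}\pi_{M'}.$$

*Proof.* Put $a=x_A$ and $b=y_B$. Both sides fix $b$ and send $x_B$ to $x'_B$. Let $c\in B\setminus\{b,x_B\}$, and choose inner points as follows:

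* $w\in K$ and $z\in M$ have $B$-coordinate $c$;
* $w'\in K'$ has $w'_A=w_A$, and we put $c'=w'_B$;
* $z'\sim y'$ has type $(z_A,c')$;
* $n\sim w$ has type $(a,b)$.

The last two exist by (F1), because $z_A\ne y'_A$, $c'\ne b$, $w_A\ne a$ and $c\ne b$. Now apply Lemma 2.1 four times.

| Same $B$-coordinate | Same $A$-coordinate | Known | Conclusion |
|---|---|---|---|
| $w,z$ | $x,n$ | $w\sim x,\ w\sim n,\ z\sim x$ | $z\sim n$ |
| $y,n$ | $w,w'$ | $y\sim w,\ y\sim w',\ n\sim w$ | $n\sim w'$ |
| $y',n$ | $z,z'$ | $y'\sim z,\ y'\sim z',\ n\sim z$ | $n\sim z'$ |
| $w',z'$ | $n,x'$ | $w'\sim n,\ w'\sim x',\ z'\sim n$ | $z'\sim x'$ |

Thus $z',y',x'$ are pairwise collinear, so $z'\in M'$. Hence both permutations send $c$ to $c'$. ∎

For a cross line $K$ and $b\in B$, let $K_b$ be the inner point of $K$ with $B$-coordinate $b$. Define
$$U(K,b)=\{\pi_K^{-1}\pi_{K'}: K'\text{ is a cross line through }K_b\}.$$
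These permutations fix $b$. By (F1), for any $c,c'\ne b$, exactly one choice of $K'$ gives a permutation sending $c$ to $c'$. In particular, $\alpha\in U(K,b)$ determines $K'$. We denote this line by $K\alpha$, so that $\pi_{K\alpha}=\pi_K\alpha$.

A *class* is an equivalence class of cross lines under the relation generated by meeting in an inner point. We say that an inner point belongs to the class of the cross lines through it.

**Theorem 2.3.** *Let $\Delta$ be a class.*

1. *The sets $U_b=U_b^\Delta:=U(K,b)$ do not depend on $K\in\Delta$. They form a special Moufang set on $B$.*
2. *The maps $\hat\alpha:K\mapsto K\alpha$ define an action of each $U_b$ on $\Delta$, and together they generate a transitive group $\hat G$. There is an epimorphism $g\mapsto\bar g$ from $\hat G$ onto $G=\langle U_b:b\in B\rangle$ such that*
$$\pi_{Kg}=\pi_K\bar g,\qquad g^{-1}\hat\beta g=\widehat{\bar g^{-1}\beta\bar g}\quad(\beta\in U_c,\ c\in B).$$
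*In particular, its kernel is central.*

*Proof.* Let $K\in\Delta$, $b\ne c$, $\alpha\in U(K,b)$ and $\beta\in U(K,c)$. Put $K'=K\alpha$ and $M=K\beta$. Lemmas 2.1 and 2.2 apply to
$$y=K_b,\qquad x=K_c,\qquad y'=M_b,\qquad x'=K'_{c^\alpha}.$$
They give a cross line $M'=y'x'$ with $\pi_{M'}=\pi_M\alpha=\pi_{K'}\alpha^{-1}\beta\alpha$. Therefore
$$\alpha\in U(M,b),\qquad \alpha^{-1}\beta\alpha\in U(K',c^\alpha),\qquad (K\beta)\alpha=(K\alpha)(\alpha^{-1}\beta\alpha). \tag{1}$$

By the first statement and symmetry, $U(\cdot,b)$ agrees on two cross lines that share an inner point with $B$-coordinate different from $b$.

We claim that also $U(K,c)=U(M,c)$. Choose any $b\ne c$ and $\alpha\ne1$ above. Consecutive lines in the sequence $K,K',M',M$ share inner points with $B$-coordinates $b,c^\alpha,b$. All of these differ from $c$, which proves the claim. So each $U(\cdot,b)$ is constant on $\Delta$.

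By definition, $U(K\alpha,b)=\alpha^{-1}U(K,b)$. Hence $\alpha^{-1}U_b=U_b$ for all $\alpha\in U_b$, and $U_b$ is a group, regular on $B\setminus\{b\}$. The second statement in (1) is the Moufang set axiom.

Clearly $(K\alpha)\alpha'=K(\alpha\alpha')$ for $\alpha,\alpha'\in U_b$, and $\hat G$ is transitive by the definition of a class. The formula $\pi_{K\alpha}=\pi_K\alpha$ gives the epimorphism. The third statement in (1) gives the conjugation formula. This proves part 2.

It remains to prove (Sp). Let $\alpha\in U_b$, and let $x$ be an inner point on $K\in\Delta$. Define $x^\alpha$ to be the inner point of $K\alpha$ with $A$-coordinate $x_A$. If $x_B=b$, then $x^\alpha=x$. Otherwise the construction of $M'$ shows that $x^\alpha$ does not depend on the cross line $K$ through $x$. So $\alpha$ acts on the inner points of $\Delta$, preserves $\sim$, and sends type $(a,c)$ to type $(a,c^\alpha)$.

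Let $c,d,e,\alpha,\beta$ be as in (Sp). Choose an inner point $w$ of $\Delta$, of type $(a,e)$. Put $u=w^\beta$ and $v=w^\alpha$; their types are $(a,c)$ and $(a,d)$. Choose $a'\in A\setminus\{a\}$, and let $n\sim w$ have type $(a',d)$. Since $\beta$ fixes $n$, we have $n\sim u$. Since $\alpha$ fixes $u$, the point $n^\alpha$, of type $(a',d^\alpha)$, is collinear with both $u$ and $v$. By symmetry, so is some inner point of type $(a',c^\beta)$.

If $d^\alpha\ne c^\beta$, then $v$ is collinear with two points of $\{a',u\}^\perp$. By regularity it is then collinear with $c$. This is impossible, since $v_B=d$. ∎

## 3. Constructing symmetries

**Proposition 3.1.** *Suppose that, for every pair $(A,B)$ as above, the groups $U_b^\Delta$ are independent of the class $\Delta$. Then every point $p$ is a centre of symmetry.*

*Proof.* Put $X=p^\perp\setminus\{p\}$. For $z\in X$, let $F_z$ be the set of lines through $z$ other than $zp$. For opposite $z,z'\in X$, the perspectivity $[z,z']:F_z\to F_{z'}$ sends a line to the line through $z'$ that meets it. Longer brackets denote compositions.

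Let $B$ be a hyperbolic line through $p$, and let $z\in B^\perp$. The bijection $b\mapsto zb$ from $B\setminus\{p\}$ to $F_z$ carries $U_p$ to a regular group $V(B,z)$ on $F_z$. These identifications are compatible with $[z,z']$ for $z,z'\in B^\perp$.

*Step 1. If $z,z'\in B^\perp$ are distinct and $y\in X$ is opposite both, then $[z,y,z',z]$ centralizes $V(B,z)$.*

If $y\in B^\perp$, this map is the identity. Otherwise $y$ is an inner point for $(B^\perp,B)$ with $y_B=p$, and $F_y$ is the set of cross lines through $y$. Under our identifications, $[y,z]$ is the map $K\mapsto z^{\pi_K}$. It is $U_p$-equivariant because $\pi_{K\alpha}=\pi_K\alpha$. The same holds for $[y,z']$, and the claim follows.

*Step 2. The group $V(B,z)$ is independent of $B$.*

Let $B\ne B'$ be hyperbolic lines through $p$ contained in $z^\perp$. Consider all maps $[z,z',z'',z]$ with $z'\in B^\perp$, $z''\in B'^\perp$ and $z,z',z''$ pairwise opposite. By Step 1 they centralize both $V(B,z)$ and $V(B',z)$. The centralizer of a transitive group is semiregular, so it suffices to show that these maps generate a transitive group.

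Take distinct $L,L'\in F_z$, and let $x=L\cap B$ and $x'=L'\cap B'$. Choose $z'\in B^\perp\setminus\{z\}$. The point $x'$ is opposite $x$. It is also opposite $z'$, since $x'\notin B=\{z,z'\}^\perp$. So the point $w$ of $z'x$ collinear with $x'$ differs from $x$ and $z'$, and is therefore opposite both $z$ and $p$.

Let $z''$ be the point of $wx'$ collinear with $p$. Then $z''\in B'^\perp\setminus\{z\}$ and $z''\ne w$, so $z''$ is opposite $z$ and $z'$. The map $[z,z',z'',z]$ sends
$$L\mapsto z'x\mapsto wx'\mapsto L',$$
as required. We now write $V_z$ for $V(B,z)$.

*Step 3. Gluing.*

Let $\Gamma$ be the opposition graph on $X$. Along an edge, $[z,z']$ conjugates $V_z$ to $V_{z'}$. Around a triangle $z,y,z'$, the resulting automorphism of $V_z$ is trivial. Both statements follow by taking $B=\{z,z'\}^\perp$.

The graph $\Gamma$ is complete multipartite with at least three parts. Every walk $z_0z_1z_2z_3$ can therefore be shortened using triangles: either $z_0z_2$ or $z_1z_3$ is an edge, or a vertex in a third part is adjacent to all four vertices. Hence every closed walk at $z$ acts trivially on $V_z$. So any element of one group $V_z$ extends to a family $(\alpha_z)_{z\in X}$, with $\alpha_z\in V_z$, that is compatible with all perspectivities.

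Such a family induces a well-defined permutation of $B\setminus\{p\}$ for each hyperbolic line $B$ through $p$. These sets partition the points opposite $p$. Extend by the identity on $p^\perp$ to obtain a permutation $\varphi$ of the points of $Q$.

All points of $B\setminus\{p\}$ have the same neighbours in $p^\perp$. If two points opposite $p$ lie on a line $L$, then $L\in F_z$ for some $z\in X$, and their images lie on $L^{\alpha_z}$. Thus $\varphi$ preserves collinearity, and so does its inverse. It is therefore a symmetry about $p$. These symmetries induce the transitive group $U_p$ on each $B\setminus\{p\}$. ∎

We now verify the hypothesis of Proposition 3.1 in each of the three cases.

## 4. Case (c): dual affine planes

We use the standard net $\mathcal N_p$ of a regular point $p$ (compare [PT, 1.3.1]). Its *net points* are the hyperbolic lines through $p$. Its *net lines* are the points $z\in p^\perp\setminus\{p\}$. A net point $H$ lies on $z$ if $z\in H^\perp$. The *direction* of $z$ is the line $pz$.

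Each net point lies on exactly one net line of each direction. Two net lines of different directions meet exactly once. There are at least three directions.

A *subplane* is a set $P$ of at least two pairwise collinear net points that contains the intersection of any two nonparallel net lines meeting $P$. The net lines meeting $P$ are the *lines of $P$*; each contains at least two points of $P$. Through the correspondence $H\mapsto H^\perp$, hypothesis (c) gives:

**(V)** *For every $p$, every triangle of $\mathcal N_p$ lies in a subplane.*

We assume (V) in this section. Two elementary facts will be used.

**(P1)** Subplanes with two common points $x,y$ are equal. Indeed, their points off $xy$ are precisely the intersections of nonparallel lines through $x$ and $y$ other than $xy$. Repeat the argument with $x$ and one such point.

**(P2)** Consequently, subplanes with a common point and a common line not through that point are equal. Also, distinct subplanes with two common parallel lines have no common point and no common line of another direction.

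Fix a net line $d$, and call its direction $\infty$. For a net point $v\notin d$, let $\langle v,d\rangle$ be the unique subplane containing $v$ and having $d$ as a line. Its intersection with $d$ is the set $D_v$ of points of $d$ collinear with $v$.

Suppose that $v,v'\notin d$ lie on a common $\infty$-line and that $D_v\cap D_{v'}\ne\emptyset$. Then $v'\in\langle v,d\rangle$, so $D_v=D_{v'}$. We obtain a permutation of the directions, fixing $\infty$, by
$$\lambda_{v,v'}:\operatorname{dir}(vm)\mapsto\operatorname{dir}(v'm)\qquad(m\in D_v).$$
Let $\Lambda(v)$ be the set of all these permutations as $v'$ varies.

**Dictionary.** Regard a net point $o$ as a hyperbolic line $A$ through $p$. Put $B=A^\perp$, identify each direction $pb$ with $b\in B$, and fix $a\in A\setminus\{p\}$.

* The net lines through $o$ are the points of $B$.
* The other net lines are the inner points $y$ with $y_A=p$.
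* The other net points collinear with $o$ correspond bijectively to the inner points $x$ with $x_A=a$, by $x\mapsto\bar x=\{p,x\}^{\perp\perp}$.
* The net point $\bar x$ lies on $x_B$, and it lies on the inner net line $y$ exactly when $x\sim y$.

**Lemma 4.1.** *Let $o\in d$, so that $d$ is a point $b\in B$. Let $x$ be an inner point of the class $\Delta$, with $x_A=a$ and $x_B\ne b$. Then $\Lambda(\bar x)=U_b^\Delta$.*

*Proof.* Let $y\sim x$ have type $(p,b)$, and put $K=yx$. Then $y$ is the $\infty$-line through $\bar x$. For $\alpha\in U_b^\Delta$, let $x'$ be the inner point of $K\alpha$ with $A$-coordinate $a$. As $\alpha$ varies, $\bar x'$ runs through all net points on $y$ collinear with $o$. So it suffices to prove $\lambda_{\bar x,\bar x'}=\alpha$.

Let $m\in D_{\bar x}$. If $m=o$, the two directions to compare are $x_B$ and $x'_B=x_B^\alpha$.

If $m\ne o$, let $z$ be the net line joining $m$ and $\bar x$. The line $zx$ of $Q$ meets $m$ in a point $y'\neq p$. This point is collinear with $b$ and lies outside $A\cup B$. So it is inner, with $y'_B=b$ and $y'\sim x$. By Lemmas 2.1 and 2.2, the cross lines $M=y'x$ and $M'=y'x'$ satisfy $\pi_{M'}=\pi_M\alpha$.

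The net line joining $m$ and $\bar x$ is the point of $M$ collinear with $p$, so its direction is $p^{\pi_M}$. Likewise the direction of $m\bar x'$ is $p^{\pi_{M'}}=(p^{\pi_M})^\alpha$. ∎

The next lemma replaces an appeal to the structure theorems of Thas–De Clerck and N. L. Johnson for such nets.

**Lemma 4.2.** *The set $\Lambda(v)$ is independent of $v\notin d$.*

*Proof.* All points and lines in this proof belong to the net. The collinearity graph on the points off $d$ is connected. So it suffices to prove $\Lambda(v)\subseteq\Lambda(w)$ when $v,w\notin d$ lie in a subplane $P$.

Suppose first that $P$ meets $d$, and use the dictionary at a point $o\in P\cap d$. Two points of $P\setminus\{o\}$ joined by a line missing $o$ correspond to inner points in the same class. Such pairs connect $P\setminus\{o\}$. Lemma 4.1 therefore gives $\Lambda(v)=\Lambda(w)$.

Now suppose that $P$ misses $d$. Take $\lambda_{v,v'}\in\Lambda(v)$ with $v'\ne v$. Choose $m\in D_v$ and a point $u\ne v$ of $P$ on $vm$. Let $c$ be the $\infty$-line through $u$, put $u'=c\cap v'm$, and let $P'$ be the subplane containing $v'$ and $u'$.

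By (P1), $P\cap\langle v,d\rangle=\{v\}$. Hence $v'\notin P$, and $P'\neq P$. The subplanes $P,P'$ share the parallel lines $vv'$ and $c$. By (P2), they are disjoint and share only $\infty$-lines. Moreover $P'$ misses $d$, since otherwise $P'=\langle v',d\rangle=\langle v,d\rangle$ would contain $v$.

The sets $D_z$, for $z\in c$, are pairwise equal or disjoint. The points of $d$ lying on lines of $P$ form the set $\bigcup_{z\in P\cap c}D_z$. Since $P\cap c=\{c\cap vn:n\in D_v\}$, this is the union of those $D_z$, $z\in c$, that meet $D_v$. As $D_{v'}=D_v$, the subplane $P'$ gives the same subset of $d$.

Each point of $d$ lies on at most one line of $P$ and at most one line of $P'$. We therefore obtain a bijection $\ell\mapsto\ell'$ between the non-$\infty$ lines of $P$ and of $P'$, defined by $\ell\cap d=\ell'\cap d$. Since $\ell\ne\ell'$, their directions differ.

Let $w\in P$, and consider the lines $\ell'$ with $w\in\ell$. They are lines of both $P'$ and $\langle w,d\rangle$, which are distinct subplanes. They cannot all have the same direction $s$, because one of the lines $\ell$ has direction $s$. So two of them meet in a point $w'\in P'\cap\langle w,d\rangle$. By (P2), all of them pass through $w'$. The line $ww'$ is common to $P$ and $P'$, so its direction is $\infty$. Thus
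$$\lambda_{w,w'}:\operatorname{dir}(\ell)\mapsto\operatorname{dir}(\ell')\qquad(w\in\ell).$$
For $w=v$, the point $w'$ is the original $v'$, by (P1).

The same argument applies with $P$ and $P'$ interchanged. So two lines meet if and only if their images meet, and hence $\operatorname{dir}(\ell')$ depends only on $\operatorname{dir}(\ell)$. Therefore $\lambda_{v,v'}=\lambda_{w,w'}\in\Lambda(w)$. ∎

**Proposition 4.3.** *If (V) holds, then every point is a centre of symmetry.*

*Proof.* Given $(A,B)$ and $b\in B$, choose $p\in A$ and take $d=b$. By (F1), every class contains inner points of every type. Lemmas 4.1 and 4.2 then show that $U_b^\Delta$ is independent of $\Delta$. Apply Proposition 3.1. ∎

## 5. Case (a): finitely many lines through a point

In this case every point lies on $q+1$ lines for some integer $q\ge2$, and every hyperbolic line has $q+1$ points. We prove (V).

The use of Schur multipliers below follows Kantor [K] and K. Thas [KT]. They worked with groups of automorphisms whose existence was assumed.

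**Lemma 5.1.** *Every class $\Delta$ has at most $q(q^2-1)$ lines.*

*Proof.* By Theorem 2.3 and (E1), $q$ is a power of a prime $r$, and $\hat G/Z\cong G=\mathrm{PSL}_2(q)$ with $Z$ central. The derived group $\hat G'$ is finite by Schur's theorem. The groups $\hat U_b$ are conjugate and generate $\hat G$, so $\hat G/\hat G'$ is an image of $U_b$. Thus $\hat G$ is finite.

If $q\ge4$, then $U_b=[U_b,G_b]$, and the conjugation formula in Theorem 2.3 shows that $\hat G$ is perfect. If $q\le3$, then $|G/G'|=q\ge|\hat G/\hat G'|$. In both cases $Z\le\hat G'$, so $Z$ is an image of the Schur multiplier of $G$.

A Sylow $r$-subgroup of $\hat G$ is $R=\hat U_b\times Z_r$, where $Z_r$ is the $r$-part of $Z$. It is abelian, so transfer gives $R\cap Z(\hat G)\cap\hat G'=1$. Hence $Z_r=1$. By (E2), $|Z|\le\gcd(2,q-1)$, and so $|\hat G|\le q(q^2-1)$. Finally, $\hat G$ is transitive on $\Delta$. ∎

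**Proposition 5.2.** *Condition (V) holds.*

*Proof.* Take a triangle in $\mathcal N_p$, and use the dictionary at one of its vertices $o$. The other two vertices correspond to inner points of a single class $\Delta$.

By (F1), every ruling contains the same number $k$ of inner points of $\Delta$. Each inner point lies on $q$ cross lines, and each cross line contains $q+1$ inner points. Hence
$$k(q+1)^2q=|\Delta|(q+1).$$
Lemma 5.1 gives $k\le q-1$. The triangle is contained in
$$P=\{o\}\cup\{\bar x:x\text{ is an inner point of }\Delta,\ x_A=a\}.$$

A net line through $o$ contains $k+1$ points of $P$. Any other net line meeting $P$ is an inner point of $\Delta$, and by (F1) it contains exactly $q$ points of $P$. Counting along the net lines through any point of $P\setminus\{o\}$ gives
$$1+k+q(q-1)\le |P|=1+(q+1)k.$$
So $k=q-1$ and equality holds. Thus $P$ consists of $q^2$ pairwise collinear net points, and every net line meeting $P$ contains $q$ of them.

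There are therefore $q$ such lines in each direction. For any two directions, their $q^2$ intersection points include all points of $P$, and hence are exactly the points of $P$. So $P$ is a subplane. ∎

By Proposition 4.3, every point is a centre of symmetry in case (a).

## 6. Case (b): regular lines

Assume that all lines are regular as well. Condition (V) can now fail, and we compare the Moufang sets directly. Fix $(A,B)$. Part 2 of the next lemma is an analogue of the symmetry axiom for Minkowski planes.

**Lemma 6.1.** *Let $K,K'$ be any cross lines, possibly in different classes, and put $f=\pi_K^{-1}\pi_{K'}$.*

1. *If $K$ and $K'$ meet, then $f^2=1$.*
2. *If $f$ interchanges two points of $B$, then $f^2=1$.*
3. *If $f$ fixes three points of $B$, then $f=1$.*

*Proof.* For distinct $b,b'\in B$, let $ab$ and $a'b'$ be the rulings through them that meet $K$. These rulings are disjoint, and their common transversals include $K$, $ab'$ and $a'b$. By regularity, a line meeting two common transversals meets all of them.

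For part 1, suppose that $b^f=b'\ne b$. Then $K'$ meets $K$ and $ab'$, so it meets $a'b$. Thus $b'^f=b$.

For part 2, suppose that $f$ interchanges $b$ and $b'$. Then $K'$ meets $ab'$ and $a'b$, so it meets $K$. Apply part 1.

For part 3, suppose that $f$ fixes $b,b',b''$ and that $K\ne K'$. A ruling $a''b''$, with $a''\ne a,a'$, then meets the two common transversals $K$ and $K'$. So it meets $ab'$, which is impossible. ∎

Let $G$ be the group of the Moufang set of a class. By Theorem 2.3, every element of $G$ has the form $\pi_K^{-1}\pi_{K'}$. Lemma 6.1 therefore shows that:

* each $U_t$ has exponent 2, and so is abelian;
* every element of $G$ that interchanges two points is an involution;
* only the identity of $G$ fixes three points.

For distinct $r,s,t\in B$, let $\mu(t;r,s)$ be the element of $U_t$ interchanging $r$ and $s$.

If $|B|=3$, there is only one possible group $U_t$, so it is independent of the class. Assume from now on that $|B|\ge4$.

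**Lemma 6.2.** *The group $G$ is simple and is generated by its two-point stabilizers.*

*Proof.* Conjugation by $\mu(r;s,t)$ takes $\mu(t;r,s)$ to $\mu(s;r,t)$. So the image of $\mu(t;r,s)$ in the elementary abelian 2-group $G/G'$ depends only on the set $\{r,s,t\}$.

Take four points, and let $e_1,\dots,e_4\in G/G'$ be the images attached to their four triples. The relation
$$\mu(t;r,s)\,\mu(t;s,u)=\mu(t;r,u)$$
shows that any three of the $e_i$ have sum zero. Hence they are all equal, and then all zero. Thus $G$ is perfect.

The group $G$ is primitive, and it is generated by the conjugates of the abelian normal subgroup $U_t$ of $G_t$. By Iwasawa's lemma, $G$ is simple.

The two-point stabilizers generate a normal subgroup. It contains $\mu(t;r,s)\mu(u;r,s)$, which is nontrivial because the two factors have different fixed points. ∎

**Proposition 6.3.** *All classes give the same Moufang set.*

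*Proof.* Let $\Delta_1,\Delta_2$ be classes, with groups $G_1,G_2$. By Theorem 2.3, the set
$$C=\{\pi_K^{-1}\pi_{K'}:K\in\Delta_2,\ K'\in\Delta_1\}$$
satisfies $G_2CG_1=C$. We claim that every $f\in C$ normalizes $G_2$.

Fix distinct $r,s\in B$, and put $H=(G_2)_{r,s}$. By 2-transitivity there is $g\in G_2$ such that $e=gf$ fixes $r$ and $s$. Let $\sigma\in G_2$ interchange $r$ and $s$. By Lemma 6.1, both $\sigma$ and $\sigma e\in C$ are involutions. Hence $\sigma$ inverts $e$.

Every element of $H$ is a product of two such elements $\sigma$, so $e$ centralizes $H$. Consequently $fHf^{-1}=g^{-1}Hg$, which is the stabilizer in $G_2$ of the ordered pair $(r,s)^{f^{-1}}$. So conjugation by $f$ permutes the two-point stabilizers of $G_2$. The claim follows from Lemma 6.2.

Since $fG_1\subseteq C$, the group $G_1$ normalizes $G_2$. By symmetry, $G_2$ normalizes $G_1$. They do not centralize each other, because a 2-transitive group on at least three points has trivial centralizer in the symmetric group. Thus
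$$1\ne[G_1,G_2]\le G_1\cap G_2,$$
and simplicity gives $G_1=G_2$.

Finally, let $\mu_1(t;r,s)$ and $\mu_2(t;r,s)$ be the involutions given by the two classes. Their product lies in this common group and fixes $r,s,t$. It is therefore trivial. Hence $U_t^{\Delta_1}=U_t^{\Delta_2}$ for every $t$. ∎

By Proposition 3.1, every point is a centre of symmetry in case (b).

## 7. The classifications

We use the following published results.

**(E3)** Suppose that, for every path $x,L,p,L',y$ with distinct points $x,p,y$ and distinct lines $L,L'$, the automorphisms fixing all points of $L\cup L'$ and all lines through $p$ are transitive on the apartments containing the path. Then the quadrangle is Moufang. This is [TPV] in the finite case and [Te] in general.

**(E4)** A finite Moufang quadrangle is classical or dual classical [FS]. Among these, the ones with all points regular are $W(q)$ and $H(3,q^2)$, up to isomorphism [PT, 3.2.1, 3.3.1].

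**(E5)** A Moufang quadrangle whose root group sequence satisfies $[U_1,U_3]=[U_2,U_4]=1$ is of indifferent, that is, mixed, type [TW, Chapters 21 and 24].

**(E6)** For opposite $x,y$, put $\operatorname{cl}(x,y)=\{z:z^\perp\cap\{x,y\}^{\perp\perp}\ne\emptyset\}$. Suppose that a finite quadrangle satisfies
$$z\in\operatorname{cl}(x,y)\iff x\in\operatorname{cl}(y,z)$$
for all pairwise opposite $x,y,z$ with a common neighbour. Then all points are regular, or all hyperbolic lines have two points, or the quadrangle is $H(4,q^2)$ [PT, 5.6.2].

**Proof of the Main Theorem.** By Sections 4–6, every point is a centre of symmetry. The apartments containing a path as in (E3) correspond to the points of $\{x,y\}^\perp\setminus\{p\}$. Since $\{x,y\}^\perp$ is a hyperbolic line through $p$, the symmetries about $p$ are transitive on these apartments. So $Q$ is Moufang by (E3). ∎

**Proof of Theorem A.** Apply case (a) of the Main Theorem and (E4). ∎

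**Proof of Theorem B.** Apply case (b) to $Q$ and to its dual. Then $Q$ is Moufang, and its root groups are the groups of symmetries about points and about lines.

Symmetries about two distinct collinear points commute. Indeed, their commutator is a symmetry about both points, and a symmetry fixing a point opposite its centre is trivial. Dually, symmetries about two distinct concurrent lines commute. Now apply (E5). ∎

**Proof of Corollary C.** By [C, Theorem 1.1], the space is the geometry of hyperbolic lines of a nondegenerate polar space of rank at least 2. Its hyperbolic lines have at least four points. Its singular lines contain transversals, and so have at least three points [C, 3.3 and 4.5].

In rank at least 3, Tits' classification shows that the finite polar space is symplectic, Hermitian or orthogonal. An orthogonal one has hyperbolic lines of size two unless it is isomorphic to a symplectic one. This proves the corollary in rank at least 3.

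In rank 2 we have a thick quadrangle. We check the hypothesis of (E6). Let $x,y,z$ be pairwise opposite, and suppose that $z\perp w$ for some $w\in\{x,y\}^{\perp\perp}$. If $w=z$, then $x\in\{y,z\}^{\perp\perp}$. Otherwise, by Cuypers' axiom (c), the points $w,y,z$ generate a transversal plane. This plane contains $x$ and the hyperbolic line through $y$ and $z$, so $x^\perp$ meets that line. In both cases $x\in\operatorname{cl}(y,z)$, and the converse follows by symmetry.

By (E6), the quadrangle is $H(4,q^2)$ or has all points regular. In the latter case Theorem A shows that it is $W(q)$ or $H(3,q^2)$. ∎
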